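# Perelman's stability theorem holds in the PL category and fails in the smooth category

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every exotic 7-sphere carries metrics with sectional curvature at least 1 that converge, without collapse, to a space that is also such a limit of standard spheres. Their diameters tend to π. This answers the diffeomorphism stability question negatively and shows that the Grove–Shiohama diameter sphere theorem has no differentiable version. In the other direction, we prove that Perelman's stability theorem holds in the piecewise linear category in all dimensions $n\ge5$. Hence diffeomorphism stability holds in dimensions 5 and 6, and it fails in every dimension $n\ge7$.

## 1. Introduction

A *noncollapsing sequence* is a sequence of closed Riemannian $n$-manifolds $M_i$ with $\sec\ge-1$ that converges in the Gromov–Hausdorff sense to a compact space $X$ of dimension $n$. Perelman's stability theorem [Pe, Ka] says that $M_i$ is homeomorphic to $X$ for large $i$.

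With two-sided curvature bounds one gets diffeomorphisms, by the Cheeger–Gromov theorem. Anderson [An] proved the same under bounded Ricci curvature and a lower injectivity radius bound, and Li and Xu [LX] proved a parametrized version for almost Riemannian submersions. As Li and Xu point out, the corresponding results under a lower sectional curvature bound [Ka, RX] give homeomorphisms. The basic open problem has been whether this loss is real.

**Diffeomorphism stability question** (see [GW, PW1, PW2]). Are all but finitely many members of a noncollapsing sequence diffeomorphic to each other?

The answer is known to be yes in the following cases:

- $X$ is smooth (Yamaguchi [Ya]), or all its points are almost regular (Kuwae–Machigashira–Shioya [KMS]).
- The singularities of $X$ lie along suitable smooth strata of codimension at most three (Pro–Wilhelm [PW1]).
- $n\le3$, by uniqueness of smooth structures, or $n=4$, by the preprint [PW2] of Pro and Wilhelm.

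Grove and Shiohama [GS] proved that $\sec\ge1$ and $\operatorname{diam}>\pi/2$ force a manifold to be homeomorphic to a sphere. Grove and Wilhelm [GW] showed that diffeomorphism stability would force it to be diffeomorphic to the standard sphere.

Positively curved exotic spheres were constructed in 2026, in preprints including those of Ouyang [Ou], He–Liu–Yau [HLY], Deng–Hu–Zhang [DHZ] and Galaz-García [GG1, GG2]. To my knowledge, neither an exotic sphere with $\sec\ge1$ and $\operatorname{diam}>\pi/2$ nor a counterexample to diffeomorphism stability was known.

Write $g_\circ$ for the unit round metric. For $0<\theta<1$, let $X^n_\theta$ be the completion of
$$\big((0,\pi)\times S^{n-1},\ dt^2+\theta^2\sin^2t\;g_\circ\big).$$
It has curvature at least 1, diameter $\pi$, and exactly two singular points.

**Theorem A.** *For every sufficiently small $\theta>0$, each of the 28 oriented homotopy 7-spheres carries a sequence of smooth metrics with $\sec\ge1$ converging to $X^7_\theta$. In particular, every exotic 7-sphere has metrics with $\sec\ge1$, volume bounded away from zero, and diameter arbitrarily close to $\pi$.*

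The diameter statement is optimal, since $\sec\ge1$ and $\operatorname{diam}=\pi$ characterize the round sphere. Theorem 3.2 gives a version in higher dimensions.

**Theorem B.** *Let $n\ge5$, and let $M_i$ and $M_i'$ be noncollapsing sequences of $n$-manifolds with the same limit $X$. For all large $i$, Perelman's homeomorphism $M_i\to X\to M_i'$ is isotopic to a PL homeomorphism. In particular, all but finitely many members of a noncollapsing sequence are PL homeomorphic.*

No assumption is made on the singularities of $X$.

**Corollary C.** *Diffeomorphism stability holds for $n=5,6$ and fails for every $n\ge7$. Together with [PW2] for $n=4$, it therefore holds exactly when $n\le6$.*

The parametrized question also has a negative answer. For any closed Riemannian manifold $N$, Theorem A gives Riemannian submersions $\Sigma^7\times N\to N$ and $S^7\times N\to N$ that converge to the same map and are not smoothly isomorphic. Their second fundamental forms and integrability tensors vanish. So the Ricci and injectivity radius hypotheses of [LX, Theorem A] cannot be replaced by lower bounds on sectional curvature and volume.

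**Method and credit.** For Theorem A we join the round metric on $S^6$ to its pullback by an exotic diffeomorphism, through positively curved metrics (§2). We then compress this path into a cone point (§3).

The diffeomorphisms and the quotient construction come from [Du, DR, Sp]. Two curvature mechanisms are due to He, Liu and Yau [HLY]; see also [GG1]. A strongly concave fibre radius dominates the curvature of a connection, and horizontality controls the terms of the wrong sign elsewhere. We reprove what we need. The new step is to use these mechanisms one dimension lower, along a path of connections on a trivial bundle.

For Theorem B we show that the Kirby–Siebenmann class vanishes on every 3-cycle (§4). The use of maps with low-dimensional fibres goes back to [GW, PW1, PW2]. Here a sheaf-theoretic dimension count replaces the construction of compatible tubular neighbourhoods, and this is what allows arbitrary singular sets.

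## 2. A path of positively curved metrics

Write $g\sim g'$ if two metrics are joined by a smooth path of metrics with $\sec>0$. Write $\mathcal K(X\wedge Y)=R(X,Y,Y,X)$.

Let $G=S^3\subset\mathbb H$ act orthogonally on $S^m$, $m\ge3$. Let $b:S^m\to G$ be smooth and *equivariant*, meaning that $b(qx)=q\,b(x)\,q^{-1}$. Then
$$\phi_b(x)=b(x)^{-1}x$$
is a diffeomorphism, with inverse $x\mapsto b(x)x$.

**Theorem 2.1.** *If $G$ has a fixed point on $S^m$, then $\phi_b^*g_\circ\sim g_\circ$.*

### Set-up

An equivariant homotopy of $b$ changes $\phi_b$ by an isotopy, so it does not affect the statement.

Let $o$ be a fixed point. Then $b(o)$ is central. Replacing $b$ by $-b$ does not change $\phi_b^*g_\circ$, so we may assume $b(o)=1$. Cutting off $\log b$ by an invariant function, we may assume $b=1$ near $o$. Precomposing with conformal dilations fixing $\pm o$, we may assume that $b=1$ outside a compact subset of the interior of
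$$D=\{s\le\pi/4\},\qquad s=\operatorname{dist}(-o,\cdot).$$

Put $A=b^{-1}db$. This $\operatorname{Im}\mathbb H$-valued one-form satisfies $q^*A=qAq^{-1}$.

Let $g$ be an invariant metric and $\psi$ an invariant function on $S^m$. For $t\in[0,1]$ and small $\varepsilon>0$, consider the hypersurface
$$P(t,\psi)=\{|v|^2=\varepsilon^2+2\varepsilon^4\psi(x)\}\subset\big(S^m\times\mathbb H,\ g+|dv+tAv|^2\big).$$
The action $q(x,v)=(qx,qv)$ on it is free and isometric. Identify the quotient with $S^m$ by $(x,v)\mapsto(v/|v|)^{-1}x$, and call the quotient metric $h(t,\psi)$.

Since $|d(bv)|=|dv+Av|$, the map $(x,v)\mapsto(x,b(x)v)$ is an equivariant isometry $P(1,\psi)\to P(0,\psi)$. It induces $\phi_b$ on the quotient. Thus
$$h(1,\psi)=\phi_b^*\,h(0,\psi).\tag{2.1}$$

The next lemma is a version of [HLY, Proposition 3.1].

**Lemma 2.2.** *There is $\Lambda>0$, depending only on $b$, with the following property. Suppose $g=g_\circ$ and $\operatorname{Hess}\psi\le-\Lambda g$ on $D$. Then for all small $\varepsilon$ and all $t\in[0,1]$, the part of $P(t,\psi)$ over $D$ has $\sec>0$.*

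*Proof.* The ambient space $E=D\times\mathbb H$ maps to $D$ by a Riemannian submersion with flat, totally geodesic fibres. Identify each tangent space isometrically with $T_xD\oplus\mathbb H$ by $(dx,\ dv+tAv)$. For tangent vectors $X+U$ and $Y+U'$, write their wedge product as $\omega=\alpha+\mu+\nu$, where
$$\alpha=X\wedge Y,\qquad\mu=X\wedge U'-Y\wedge U,\qquad\nu=U\wedge U'.$$

The map $v\mapsto-v$ is an isometry. So the curvature components with an odd number of vertical entries are $O(|v|)$, and the others differ from their values at $v=0$ by $O(|v|^2)$.

At $v=0$ the purely horizontal components are those of $D$, and the purely vertical components vanish. The integrability tensor vanishes there, so O'Neill's formula gives $R(X,U,U,X)=0$. By polarization, $R(X,U',U,Y)$ is skew in $(X,Y)$ and skew in $(U,U')$. Hence, at $v=0$, the part of $\mathcal K_E(\omega)$ that is quadratic in $\mu$ is a bilinear function of $\alpha$ and $\nu$.

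It follows that, for $|v|\le2\varepsilon$ and $\varepsilon$ small,
$$\begin{aligned}\mathcal K_E(\omega)&\ge|\alpha|^2-C|\alpha||\nu|-C\varepsilon|\mu|(|\alpha|+|\nu|)-C\varepsilon^2|\omega|^2\\&\ge\tfrac12|\alpha|^2-C_1\varepsilon^2|\mu|^2-C_1|\nu|^2,\end{aligned}$$
where $C$ and $C_1$ depend only on $b$. Set $\Lambda=8C_1+8$.

The hypersurface is a level set of $\Phi=\frac12|v|^2-\varepsilon^4\psi$. The gradient flow of $\frac12|v|^2$ dilates $v$, so the Hessian of this function is the form $|U|^2$. The Hessian of $\psi$ on $E$ is $\operatorname{Hess}\psi(X,X)+O(|X||U|+|U|^2)$. Therefore, for $\varepsilon$ small in terms of $\psi$, we have along the hypersurface
$$\operatorname{Hess}\Phi\ge\tfrac12\big(|U|^2+\Lambda\varepsilon^4|X|^2\big),\qquad|\nabla\Phi|^2\le2\varepsilon^2.$$
The determinant is monotone on positive definite $2\times2$ matrices. So the Gauss equation gives
$$\begin{aligned}\mathcal K_P(\omega)&\ge\mathcal K_E(\omega)+\frac{|\nu|^2+\Lambda\varepsilon^4|\mu|^2}{8\varepsilon^2}\\&\ge\tfrac12|\alpha|^2+\varepsilon^2|\mu|^2+\Big(\frac1{8\varepsilon^2}-C_1\Big)|\nu|^2.\end{aligned}$$
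This is positive for $\omega\ne0$ and small $\varepsilon$. ∎

Let $K_1,K_2,K_3$ be the action fields of $i,j,k$ on $S^m$. For tangent vectors $X,Y$ put
$$Z_a=\langle Y,K_a\rangle X-\langle X,K_a\rangle Y.$$

**Lemma 2.3.** *For every $\Lambda>0$ there are an invariant metric $g\sim g_\circ$ and an invariant function $\psi$ such that $g=g_\circ$ and $\operatorname{Hess}\psi\le-\Lambda g$ on $D$, and*
$$\mathcal K_g(X\wedge Y)>\sum_a\operatorname{Hess}\psi(Z_a,Z_a)\tag{2.2}$$
*for all linearly independent $X,Y$ at every point of $S^m$.*

*Proof.* Fix a small $\eta>0$, and put $s_1=\pi/2+2/\eta$ and $\ell=s_1+\eta\arccos\eta$. Choose a smooth function $f$ on $[0,\ell]$, with $f''<0$ in the interior, such that
$$f=\sin s\ \text{ on }[0,\pi/2],\qquad f=\eta\sin\frac{\ell-s}{\eta}\ \text{ on }[s_1,\ell].$$
This is possible because the slope of the chord over $[\pi/2,s_1]$ lies strictly between the end slopes $0$ and $-\eta$.

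Let $g=ds^2+f^2g_{S^{m-1}}$, placed on $S^m$ by a radial reparametrization that fixes $D$. It has positive curvature. Rescaling $\ell$ to $\pi$ and interpolating the profile linearly with $\sin s$ shows that $g\sim g_\circ$.

Choose $\psi=\psi(s)$ equal to $2\Lambda\cos s$ on $D$ and constant near $\ell$, with
$$-2\Lambda\le\psi'\le0,\qquad\psi''\le0\ \text{ on }[0,s_1],\qquad\psi''\le4\Lambda/\eta\ \text{ on }[s_1,\ell].$$

Write $X\wedge Y=\partial_s\wedge W+\omega'$, with $W$ and $\omega'$ tangent to the level spheres. Then
$$\mathcal K_g(X\wedge Y)=-\frac{f''}{f}|W|^2+\frac{1-f'^2}{f^2}|\omega'|^2.$$
The $K_a$ are tangent to the level spheres, and $\sum|K_a|^2\le Cf^2$ with $C$ depending only on the action. Hence the right side of (2.2) is at most
$$Cf^2(\psi'')_+|W|^2+C(\psi'ff')_+|\omega'|^2.$$

The first coefficient vanishes on $[0,s_1]$. On $[s_1,\ell]$ it is at most $4C\Lambda\eta$, while $-f''/f=\eta^{-2}$.

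The second coefficient vanishes on $[0,\pi/2]$. On $[\pi/2,\ell]$ we have $f|f'|\le\eta$, so it is at most $2C\Lambda\eta$, while $(1-f'^2)/f^2\ge1-\eta^2$.

Thus (2.2) holds for small $\eta$. At the two poles it holds because $K_a=0$. ∎

*Proof of Theorem 2.1.* Take $\Lambda$ from Lemma 2.2, and then $g,\psi$ from Lemma 2.3.

For $\tau\in[0,1]$, the space $P(0,\tau\psi)$ is the warped product with base metric $g+dr^2$, fibre $S^3$, and warping function $r=\varepsilon\sqrt{1+2\varepsilon^2\tau\psi}$. Use the orthonormal fibre frame $iv/r,\ jv/r,\ kv/r$. A vector $X+U$ is perpendicular to the $G$-orbit exactly when $U_a=-\langle X,K_a\rangle/r$. For two such vectors, the warped product formula gives the curvature
$$\mathcal K(X\wedge Y)-r^{-3}\sum_a\operatorname{Hess}r(Z_a,Z_a)+\frac{1-|\nabla r|^2}{r^2}|U\wedge U'|^2,\tag{2.3}$$
where the base quantities refer to $g+dr^2$. If the two vectors are independent, so are $X$ and $Y$.

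As $\varepsilon\to0$, we have $g+dr^2\to g$ smoothly and $r^{-3}\operatorname{Hess}r\to\tau\operatorname{Hess}\psi$, and the last term is nonnegative. By (2.2), the positivity of $\mathcal K_g$, and compactness of the Grassmannian, (2.3) is positive for small $\varepsilon$, uniformly in $\tau$. Fix such an $\varepsilon$ for which Lemma 2.2 also holds. O'Neill's formula gives $h(0,\psi)\sim h(0,0)$.

Expression (2.3) is also positive for every constant $r$. As $r\to\infty$ the quotient metrics converge smoothly to $g$; this is a Cheeger deformation. Hence
$$h(0,\psi)\sim h(0,0)\sim g\sim g_\circ.$$

Finally, every $h(t,\psi)$ has positive curvature. Over $D$ this follows from Lemma 2.2. Outside $D$ we have $A=0$, so it follows from (2.3). By (2.1),
$$g_\circ\sim h(0,\psi)\sim h(1,\psi)=\phi_b^*h(0,\psi)\sim\phi_b^*g_\circ.\qquad∎$$

## 3. Compressing the path into a cone point

**Proposition 3.1.** *Let $\phi$ be a diffeomorphism of $S^m$ with $\phi^*g_\circ\sim g_\circ$. For every sufficiently small $\theta>0$, the twisted sphere $D^{m+1}\cup_\phi D^{m+1}$ carries metrics with $\sec\ge1$ converging to $X^{m+1}_\theta$.*

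*Proof.* Let $g_u$, $u\in[0,1]$, be a path from $g_\circ$ to $\phi^*g_\circ$ that is constant near its ends and has $\sec\ge k>0$.

*Step 1: the neck.* On $[1,s_1]\times S^m$, where $s_1=e^L$, consider
$$ds^2+F(s)^2g_{(\log s)/L},\qquad F(s)=c\sqrt s.$$
The level sets have shape operator $S=\frac1{2s}(I+L^{-1}g_u^{-1}\partial_ug_u)$. For $L$ large and $c$ small, we obtain the following estimates, with $C$ depending only on the path.

- The radial curvature operator is $-\partial_sS-S^2=\frac1{4s^2}(I+O(1/L))\ge\frac1{8s^2}$.
- By the Gauss equation, planes tangent to a level have curvature at least $\frac{k}{c^2s}-\frac C{s^2}\ge\frac{k}{2c^2s}$.
- By the Codazzi equation, $|R(X,Y,Z,\partial_s)|\le\frac{C}{Lcs^{3/2}}$ for unit vectors $X,Y,Z$ tangent to a level.

Every plane has an orthonormal basis $X,\ \lambda_1Y+\lambda_2\partial_s$, with $X,Y$ orthonormal and tangent to a level. Its curvature is at least
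$$\frac{k\lambda_1^2}{2c^2s}-\frac{2C|\lambda_1\lambda_2|}{Lcs^{3/2}}+\frac{\lambda_2^2}{8s^2}.$$
This is positive once $L^2>16C^2/k$. Fix such $L$ and $c<1$.

*Step 2: the two ends.* Extend $F$ to the left, with $F''<0$, so that $ds^2+F^2g_\circ$ closes up in a round cap. This is possible because $0<F'(1)<1$.

Let $0<\theta<F'(s_1)$. Extend $F$ to the right so that $F''<0$ on $[s_1,s_2)$ and $F'=\theta$ on $[s_2,\infty)$, and use the metric $ds^2+F^2\phi^*g_\circ$ there. We obtain a metric on $\mathbb R^{m+1}$ that has positive curvature for $s<s_2$.

*Step 3: bending.* Let $\chi\ge0$ be a smooth function that vanishes for $s\le s_1$ and equals 1 for $s\ge(s_1+s_2)/2$. Replace $F$ by the solution of
$$F_\lambda''/F_\lambda=F''/F-\lambda^2\chi,\qquad F_\lambda=F\ \text{ for }s\le s_1.$$
As $\lambda\to0$, $F_\lambda\to F$ smoothly on compact sets. On $[s_1,s_2]$ the radial curvature is $-F''/F+\lambda^2\chi$, and the tangential curvature has a uniform positive lower bound. So $\sec\ge\lambda^2$ on $\{s\le s_2\}$ for small $\lambda$. For $s\ge s_2$,
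$$F_\lambda(s)=\lambda^{-1}\theta_\lambda\sin\big(\lambda(s-s_2)+t_\lambda\big),\qquad\theta_\lambda\to\theta,\quad t_\lambda\to0.$$

Cut at the first maximum of $F_\lambda$ and multiply the metric by $\lambda^2$. The result is a disc with $\sec\ge1$. Outside a set of diameter $O(\lambda)$, it is isometric to $\{t_\lambda\le t\le\pi/2\}\subset X_{\theta_\lambda}$, by a map whose angular part is $\phi$.

The same function $F_\lambda$, with the constant path $g_\circ$, gives a second such disc whose angular identification is the identity. The two discs glue smoothly along the equator to give $D^{m+1}\cup_\phi D^{m+1}$. As $\lambda\to0$ these metrics converge to $X_\theta$, and their volumes tend to $\theta^m\operatorname{vol}(S^{m+1})$. ∎

Theorem 2.1 and Proposition 3.1, applied also with $\phi=\mathrm{id}$, give the following.

**Theorem 3.2.** *Let $S^3$ act orthogonally on $S^{n-1}$, $n\ge4$, with a fixed point, and let $b$ be equivariant. For all small $\theta$, both $S^n$ and $\Sigma_b=D^n\cup_{\phi_b}D^n$ carry metrics with $\sec\ge1$ converging to $X_\theta^n$.*

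*Proof of Theorem A.* Let $G$ act by conjugation on $S^6\subset\operatorname{Im}\mathbb H\oplus\mathbb H$. It fixes $(0,1)$. The map
$$b(p,w)=\frac{w}{|w|}\,e^{\pi p}\,\frac{\bar w}{|w|},\qquad b(p,0)=-1,$$
is smooth and equivariant. By [Du; DPR, Theorem 1; DR, §3], the spheres $\Sigma_{b^j}$, $j\in\mathbb Z$, represent all 28 oriented homotopy 7-spheres. Apply Theorem 3.2 to finitely many of them. ∎

Galaz-García [GG2, Theorem A] shows that the representation $\mathbb R^3\oplus\mathbb H^k$, which is trivial on $\mathbb R^3$, yields an exotic $\Sigma_b$ whenever $k\ge2$ and $k\not\equiv63\pmod{64}$. Combined with that result, Theorem 3.2 gives exotic spheres with $\sec\ge1$ and diameter arbitrarily close to $\pi$ in every dimension $n\ge7$ with $n\equiv3\pmod4$ and $n\not\equiv255\pmod{256}$.

## 4. PL stability

Homology and cohomology in this section have coefficients in $\mathbb F=\mathbb Z/2$.

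Using Perelman's homeomorphisms, we regard $M_i$ and $M_i'$ as smooth Riemannian structures on the closed topological manifold $X$. Their distance functions converge uniformly to that of $X$. We write $d_a$ for the distance from $a$ and $\tilde\angle$ for comparison angles. We write $\angle_y(a,b)$ for the least angle in $X$ between minimizing geodesics from $y$ to $a$ and to $b$.

### 4.1. Results used

**(F1) Parametrized stability** [Pe; Ka, §7]. Suppose $\tilde\angle a_jya_l>\pi/2$ for $j\ne l$, and $\tilde\angle a_jyw>\pi/2$ for all $j$ and some $w$. Then a neighbourhood of $y$ admits open embeddings $\theta_i$ into $M_i$, converging uniformly to the inclusion, with $d^{M_i}_{a_j}\circ\theta_i=d^X_{a_j}$ for all $j$.

**(F2) Strainers and strata** [BGP, §§9–10]. The points whose tangent cone does not split off $\mathbb R^{k+1}$ form a set of Hausdorff dimension at most $k$. For small $\delta$, the distance map of an $(n,\delta)$-strainer is a 2-bi-Lipschitz chart on a ball whose radius depends only on $n$, $\delta$ and the length of the strainer.

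**(F3) Local contractibility** [EK, Theorem 5.1]. Let $K$ be a compact subset of an open set $V\subset\mathbb R^d$. The open embeddings $V\to\mathbb R^d$ close to the inclusion can be deformed, continuously and keeping the inclusion fixed, to embeddings that are the identity on $K$.

**(F4) The Kirby–Siebenmann class** [KS, Essays I, IV, V]. We have $\mathrm{TOP}/\mathrm{PL}\simeq K(\mathbb F,3)$. So an isomorphism between the topological microbundles underlying two vector bundles over a space $N$ has a difference class in $H^3(N)$. This class is natural and homotopy invariant, and it vanishes for linear isomorphisms. A homeomorphism between closed smooth manifolds of dimension at least 5 is isotopic to a PL homeomorphism if the class of its tangent microbundle map vanishes.

**(F5) Low dimensions** [KS, Essay V, §5; Ha]. For $d\le3$, the inclusion of the smooth germs into the germs of homeomorphisms of $(\mathbb R^d,0)$ is a weak equivalence of simplicial groups. Equivalently, $\mathrm{TOP}(d)/O(d)$ is contractible.

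Let $\kappa_i\in H^3(X)$ be the class of $\mathrm{id}:M_i\to M_i'$. Since $H_3(X)$ is finite, it suffices to show that each $z\in H_3(X)$ satisfies $\langle\kappa_i,z\rangle=0$ for large $i$.

### 4.2. Frames

Fix constants $1\gg\eta\gg\delta_1\gg\delta>0$, chosen in this order and depending only on $n$. Constants in $O(\cdot)$ depend only on $n$.

Let $\mathcal R\subset X$ be the open set of $(n,\delta_1)$-strained points. Since $X$ is a closed manifold, its tangent cones have no boundary. A tangent cone that splits off $\mathbb R^{n-1}$ is therefore Euclidean. So $X\setminus\mathcal R$ has Hausdorff dimension at most $n-2$.

A *label* is a pair $(a,a^*)$ of points of $X$, usually written $a$. A finite set $A$ of labels is a *frame at $y$* if there is a point $w$ such that, for all $a\in A$ and all $b\in A\setminus\{a\}$,
$$\tilde\angle aya^*>\pi-\delta,\qquad\tilde\angle ayb>\frac\pi2,\qquad\tilde\angle a^*yb>\frac\pi2-\eta,\qquad\tilde\angle ayw>\frac\pi2.$$
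The set $U_A$ of such $y$ is open, and subsets of frames are frames. The directions to the points of a frame are orthonormal up to $O(\eta)$, so $|A|\le n$.

We define a poset $\mathcal Q$ of *conditions* $q$, each with an open set $U_q$:

- $q=(A,\mathrm{top})$, with $|A|\ge n-3$ and $U_q=U_A$;
- $q=(A,\mathrm{sm})$, with $A$ possibly empty and $U_q=U_A\cap\mathcal R$.

We discard conditions with $U_q=\emptyset$. The order is the product of inclusion and $\mathrm{top}<\mathrm{sm}$, so larger conditions have smaller open sets. Put $\mathcal Q_y=\{q:y\in U_q\}$. Topological terms applied to a poset refer to its order complex.

**Lemma 4.1.**

1. *If $y\in\mathcal R$, then $\mathcal Q_y$ is contractible.*
2. *If $T_yX$ splits off $\mathbb R^{n-3}$, then $\mathcal Q_y$ is nonempty.*
3. *If $T_yX$ splits off $\mathbb R^{n-2}$, then $\mathcal Q_y$ is connected.*

*Proof.* For (1), the inequalities $(A,\cdot)\le(A,\mathrm{sm})\ge(\emptyset,\mathrm{sm})$ contract the poset.

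Let $\xi$ be a unit vector in the Euclidean factor of $T_yX$. Say that a label *lies along* $\xi$ if all directions to $a$ and to $a^*$ are within $\eta/100$ of $\xi$ and $-\xi$, respectively.

We use the following move. Suppose the labels of a frame lie along vectors $\xi_a$, and $\xi$ makes an angle in $(\pi/2+\eta/4,\ \pi/2+3\eta/4)$ with each $\xi_a$. Then the frame can be enlarged by a label along $\xi$. To see this, take two points very near $y$ on geodesics whose directions are very near $\pm\xi$. Take $w$ nearer still, in a direction close to that of $-\xi-\sum\xi_a$. The first variation formula gives the required comparison angles. One new label can be chosen to serve for finitely many such frames at once.

Call a tuple of unit vectors *ideal* if all its mutual angles equal $\pi/2+\eta/2$. Applying the move successively to an ideal $(n-3)$-tuple proves (2).

For (3) we may assume $y\notin\mathcal R$. Then $T_yX$ is the product of $\mathbb R^{n-2}$ and a two-dimensional cone whose angle is bounded away from $2\pi$ in terms of $\delta_1$. Almost antipodal directions in such a product are close to the Euclidean factor. Since $\delta\ll\delta_1$, every label of a frame at $y$ lies along some $\xi_a\in\mathbb R^{n-2}$.

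Start from any element of $\mathcal Q_y$ and pass to a subframe with $n-3$ labels. By linear algebra, some unit vector $\xi\in\mathbb R^{n-2}$ makes angle exactly $\pi/2+\eta/2$ with all the $\xi_a$. Add a label along $\xi$, delete one of the original labels, and repeat. This path in $\mathcal Q_y$ reaches a frame that lies along an ideal $(n-2)$-tuple.

Two frames along ideal tuples within $\eta/100$ of each other are in the same component. Indeed, delete the first label of each, add a common new label, and continue with the other labels.

Finally, the unordered ideal $(n-2)$-tuples form a connected space. They are a single $O(n-2)$-orbit, and a transposition is realized by a reflection. This proves (3). ∎

### 4.3. Labelling a 3-cycle

**Lemma 4.2.** *For each $z\in H_3(X)$ there are a finite 3-dimensional simplicial complex $N$, a map $c:N\to X$ with $z\in c_*H_3(N)$, and a condition $q(\sigma)$ for each closed simplex $\sigma$, such that*
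$$c(\sigma)\subset U_{q(\sigma)},\qquad q(\tau)\ge q(\sigma)\ \text{ whenever }\tau\subset\sigma.$$

*Proof.* Let $Y$ be the homotopy colimit of the sets $U_q$. It is glued from the pieces $U_{q_p}\times\Delta^p$, one for each chain $q_0<\dots<q_p$, and it maps to $X$ and to $|\mathcal Q|$. We claim that $H_3(Y)\to H_3(X)$ is onto.

Let $\mathbb F_U$ denote the constant sheaf on $U$ extended by zero. Consider the bounded complex of sheaves
$$\mathcal C_p=\bigoplus_{q_0<\dots<q_p}\mathbb F_{U_{q_p}}\quad(p\ge0),\qquad\mathcal C_{-1}=\mathbb F_X,$$
with $\mathcal C_p$ placed in cohomological degree $-p$. Its stalk at $y$ is the augmented chain complex of $\mathcal Q_y$. So its homology sheaf $\mathcal H_p$ has stalks $\tilde H_p(\mathcal Q_y)$.

We use Poincaré duality in its sheaf form [Br]: the sheaves of singular chains give a soft resolution of $\mathbb F_X$ whose compactly supported sections over $U$ compute $H_{n-*}(U)$. Tensoring $\mathcal C_{\ge0}$ with this resolution and taking sections gives the usual double complex for the homology of $Y$. Thus $\mathbb H^{n-j}(X;\mathcal C_{\ge0})=H_j(Y)$, and there is an exact sequence
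$$H_3(Y)\to H_3(X)\to\mathbb H^{n-2}(X;\mathcal C).$$
By the hypercohomology spectral sequence, it suffices to show
$$H^{n-2+p}(X;\mathcal H_p)=0\qquad\text{for all }p\ge-1.\tag{4.1}$$

If the stalks of a sheaf of $\mathbb F$-vector spaces on $X$ vanish outside a set $S$ of Hausdorff dimension at most $d$, then its cohomology vanishes above degree $d$. Indeed, cohomology on the compact space $X$ commutes with direct limits. By direct limits and extensions we reduce to a sheaf generated by one local section. Such a sheaf is $\mathbb F_T$ for a locally closed set $T\subset S$. Its cohomology is $H^*_c(T)$, and $T$ has topological dimension at most $d$.

By Lemma 4.1 and (F2), we can apply this with $d=n-4$ for $p=-1$, with $d=n-3$ for $p=0$, and with $d=n-2$ for $p\ge1$. This proves (4.1), and hence the claim.

A lift of $z$ is carried by a map $N\to Y$ from a finite 3-complex. Subdivide $N$ so that, for each vertex $v$, some barycentric coordinate $q(v)$ of $|\mathcal Q|$ is positive on the closed star of $v$. For each simplex $\sigma$ the elements $q(v)$, $v\in\sigma$, form a chain. Let $q(\sigma)$ be its minimum. ∎

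The conclusion persists under subdivision if each new simplex inherits the condition of its carrier. We now fix $N$, $c$ and the conditions.

### 4.4. Local embeddings

Call a point $a$ *straight at $y$* if $\tilde\angle aya^*>\pi-\delta_1$ for some $a^*$. Fix a finite set $\mathcal F\subset X$ containing the points of all labels used on $N$. We also include the points of finitely many $(n,\delta_1)$-strainers whose strained sets cover the images of all simplices of type sm.

For $a\in\mathcal F$, let $u_a$ and $u_a'$ be mollifications of $d_a$ on $M_i$ and on $M_i'$. For each $i$ the mollification is chosen last, as fine as needed. Only finitely many requirements will be imposed on it. Write $u_A=(u_a)_{a\in A}$.

Suppose $a,b\in\mathcal F$ are straight at $y$. Then, on a fixed neighbourhood of $y$ and for large $i$,
$$|\nabla u_a-\nabla d_a|=O(\delta_1)\ \text{ a.e.},\qquad\langle\nabla u_a,\nabla u_b\rangle=\cos\angle_y(a,b)+O(\delta_1).\tag{4.2}$$
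The same holds on $M_i'$.

To prove this, note that in $M_i$ every direction to $a$ is within $\delta_1$ of the negative of every direction to $a^*$. With upper semicontinuity of the sets of directions, this gives the first estimate. For the second, apply lower semicontinuity of angles to the pairs $(a,b)$ and $(a^*,b)$, and use $\angle_y(a,b)+\angle_y(a^*,b)\ge\pi-3\delta_1$.

In particular, $u_A$ and $u_A'$ are submersions near every point of $U_A$. If $B\subset\mathcal F$ consists of one point from each pair of an $(n,\delta_1)$-strainer at $y$, then near $y$
$$du_a=\sum_{b\in B}\cos\angle_y(a,b)\,du_b+O(\delta_1),\tag{4.3}$$
with the same constant coefficients on $M_i$ and on $M_i'$.

A *small family* on an open set $V\subset X$ consists, for each large $i$, of a continuous compact family of open embeddings $H_t:V\to X$. These are required to converge to the inclusion as $i\to\infty$, uniformly in all variables.

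The family *satisfies* $(A,\mathrm{top})$ if
$$u_A'\circ H_t=u_A.$$
It *satisfies* $(A,\mathrm{sm})$ if two further requirements hold. First, the $H_t$ are smooth embeddings from $M_i$ to $M_i'$, continuous in $t$ in the $C^\infty$ topology. Second, whenever $a\in\mathcal F$ is straight at $y\in V$,
$$|d(u_a'\circ H_t)-du_a|=O(\delta_1)\quad\text{near $y$, for all $t$ and large }i.\tag{4.4}$$

By (4.3), it is enough to check (4.4) for the members of one strainer at $y$, at the cost of a larger constant. Each use of the next lemma also increases this constant. We use the lemma only four times in succession for smooth families, so the constant is bounded in terms of $n$.

**Lemma 4.3.** *Let $\sigma$ be a simplex of $N$ and $y\in c(\sigma)$. Let $q$ be either $q(\sigma)$ or the vacuous condition $(\emptyset,\mathrm{top})$. Every neighbourhood $V$ of $y$ contains a neighbourhood $V'$ with the following property. Any small family on $V$ that satisfies $q$ and is parametrized by the boundary of a disc extends, after restriction to $V'$, to a small family over the disc that satisfies $q$.*

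For the 0-dimensional disc this asserts existence.

*Proof.* We repeatedly use the fact that open embeddings converging uniformly to an open embedding eventually cover each compact subset of its image.

*The case $q=(A,\mathrm{sm})$.* Choose a strainer $B\subset\mathcal F$ at $y$. By (4.3), $du_A=L\,du_B+O(\delta_1)$, where $L$ is a constant matrix whose rows are orthonormal up to $O(\eta)$. Let the rows of $L^\perp$ be an orthonormal basis of their orthogonal complement. Put
$$\Psi=(u_A,\ L^\perp u_B),\qquad\Psi'=(u_A',\ L^\perp u_B').$$
Each of these differs from a fixed almost orthogonal transform of the strainer chart by an $O(\delta_1)$-Lipschitz map. By (F2) they are smooth, uniformly bi-Lipschitz charts on a fixed ball, and they have the same uniform limit.

Read a small family in these charts, as $\Psi'H_t\Psi^{-1}$. Satisfying $q$ then means preserving the first $|A|$ coordinates and having derivative $I+O(\delta_1)$. The identity has these properties. They are preserved by convex combinations, as is smallness. On a convex domain the derivative bound implies injectivity. So we can cone off the boundary family linearly to the identity.

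*The case $q=(A,\mathrm{top})$.* We first adjust the maps from (F1) so that
$$u_A\circ\theta_i=d_A^X=u_A'\circ\theta_i'.\tag{4.5}$$

Fix $i$, and work in $M_i$ on a compact neighbourhood of $y$ where (4.2) holds. Choose smooth vector fields $W_a$ with $|W_a|\le2$ and $W_a(d_b)=\delta_{ab}+O(\delta_1)$ almost everywhere. For example, take the fields dual to the differentials of one fixed mollification. For a finer mollification, set
$$E(x,t)=u_A\Big(\exp_x\sum_at_aW_a(x)\Big)-d_A(x).$$
For $t$ in a small ball that is independent of the mollification, $\partial_tE=I+O(\delta_1)$ and $E$ is locally $O(\delta_1)$-Lipschitz in $x$. Also $E(x,0)\to0$ uniformly as the mollification is refined.

The contraction principle gives a solution $t(x)$ of $E(x,t(x))=0$ that is uniformly small and locally $O(\delta_1)$-Lipschitz. The map $\zeta(x)=\exp_x\sum t_a(x)W_a(x)$ is then a small Lipschitz perturbation of the identity, and it is uniformly as close to the identity as we wish. So it is an open embedding, and $u_A\circ\zeta=d_A$. Replacing $\theta_i$ by $\zeta\circ\theta_i$, and doing the same on $M_i'$, gives (4.5).

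Since $u_A$ is a submersion, (4.5) shows that $d^X_A$ is the first projection in some product chart $\mathbb R^{|A|}\times\mathbb R^{n-|A|}$ at $y$. In this chart, the maps $(\theta_i')^{-1}H_t\theta_i$ preserve the first coordinate and converge uniformly to the inclusion. Apply (F3) in the second factor, treating $t$ and the first coordinate as parameters. On a smaller product neighbourhood this contracts the family to $\theta_i'\theta_i^{-1}$, through small families that satisfy $q$. ∎

### 4.5. Proof of Theorem B

*Step 1: a family over $N$.* By compactness and a Lebesgue number argument, for each $\rho>0$ there is $\rho'\in(0,\rho/4)$ such that Lemma 4.3 holds with $V=B(y,\rho/2)$ and $V'=B(y,2\rho')$, for all $\sigma$ and all $y\in c(\sigma)$. Choose $\rho_0>\rho_1>\dots>\rho_8$ successively in this way. Then subdivide $N$ so that every $c(\sigma)$ has diameter less than $\rho_8$.

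Faces carry stronger conditions than the simplices containing them. So we can apply Lemma 4.3 over the skeleta of dimensions $0,1,2,3$ in turn. For large $i$ this gives a continuous family of open embeddings
$$H_p:B(c(p),\rho_4)\to X,\qquad p\in N,$$
that satisfies $q(\sigma)$ over each simplex $\sigma$.

Next apply the lemma with the vacuous condition to the cells $\sigma\times[0,1]$, again in order of dimension. This deforms the family, on the balls of radius $\rho_8$, to the family of inclusions.

Fix a large $i$ and put $c'(p)=H_p(c(p))$. The germs of the $H_p$ at the points $c(p)$ form an isomorphism of topological microbundles
$$c^*TM_i\to(c')^*TM_i'.$$
By the deformation just constructed, its class in (F4) is $c^*\kappa_i$.

*Step 2: smoothing the germs.* The simplices of type sm form a subcomplex, and over it the germs are already smooth. We make the germs smooth over the other simplices by induction on dimension, always keeping the equations $u_A'\circ H_p=u_A$.

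Let $q(\sigma)=(A,\mathrm{top})$, and suppose the germs over $\partial\sigma$ are smooth. Over $\sigma$, choose continuous families of smooth charts centred at $c(p)$ and $c'(p)$ in which $u_A$ and $u_A'$ are, up to constants, the first projection. The germs take the form
$$(x,v)\mapsto(x,h_p(x,v)),\qquad v\in\mathbb R^d,\quad d=n-|A|\le3,\quad h_p(0,0)=0.$$
The homotopy $h_p(tx,v)$ retracts germs of this form to germs of homeomorphisms of $(\mathbb R^d,0)$, and it preserves smoothness. By (F5), the family over $\sigma$ can therefore be deformed, relative to $\partial\sigma$ and through germs of this form, to a family of smooth germs.

The simplices containing $\sigma$ have type top, and their frames are contained in $A$. So the deformation extends over them by homotopy extension and preserves their conditions. This completes the induction.

We have deformed the microbundle isomorphism to one that is smooth on each fibre. By rescaling, it deforms further to its fibre derivative, which is linear. Hence $c^*\kappa_i=0$, and $\langle\kappa_i,z\rangle=0$.

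This holds for each $z\in H_3(X)$ once $i$ is large. So $\kappa_i=0$ for large $i$, and (F4) gives the first assertion of Theorem B. The second follows by applying the first to pairs of subsequences. ∎

## 5. Proof of Corollary C

The space $\mathrm{PL}/O$ is 6-connected, so PL homeomorphic smooth manifolds of dimension at most 6 are diffeomorphic. Theorem B therefore gives diffeomorphism stability for $n=5,6$.

Now let $n=7+k$ with $k\ge0$, and let $\Sigma$ be an exotic 7-sphere. By Theorem A, the manifolds $\Sigma\times T^k$ and $S^7\times T^k$ carry metrics with $\sec\ge0$ converging to $X^7_\theta\times T^k$. Interlacing them gives a noncollapsing sequence. It remains to recall why the two manifolds are not diffeomorphic.

Suppose they are, with $k\ge1$. After composing with a linear automorphism of $T^k$, we may assume that the diffeomorphism induces the identity on $\pi_1$. It then lifts to a diffeomorphism
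$$\Sigma\times T^{k-1}\times\mathbb R\cong S^7\times T^{k-1}\times\mathbb R.$$
So $\Sigma\times T^{k-1}$ and $S^7\times T^{k-1}$ are $h$-cobordant. Since $\operatorname{Wh}(\mathbb Z^{k-1})=0$, they are diffeomorphic. By induction $\Sigma\cong S^7$, a contradiction. ∎
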